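\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The least singular value of a random symmetric matrix]{Sharp asymptotics for the least singular value of a random symmetric matrix with finite variance}
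\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $n\times n$ symmetric matrix whose entries on and above the diagonal are independent copies of an arbitrary real random variable of variance one. We prove that, uniformly in $\eps\ge0$,
\[ \P(\smin(A)\le \eps n^{-1/2})=(1+o(1))F(\eps)+O(e^{-cn}), \]
where $F$ is the limiting distribution function in the gaussian case, which satisfies $F(\eps)\sim2\eps/\pi$ as $\eps\to0$. Campos, Jenssen, Michelen and Sahasrabudhe proved the upper bound $C\eps+e^{-cn}$ for centred subgaussian entries. Our theorem removes both hypotheses, finds the optimal constant, and gives the symmetric form of the Spielman--Teng conjecture. Under the same assumption we also show that the expected eigenvalue count follows the semicircle law on exponentially short intervals, and that bulk universality holds at every fixed energy.
\end{abstract}

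\maketitle

\section{Introduction}

For a real random variable $\zeta$, write $A\sim\Sym_n(\zeta)$ if $A$ is an $n\times n$ symmetric matrix and $(A_{ij})_{i\le j}$ are independent copies of $\zeta$. Let $\smin(A)$ be the least singular value of $A$. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved that if $\zeta$ is subgaussian, with mean $0$ and variance $1$, then
\begin{equation}\label{eq:CJMS}
\P(\smin(A)\le\eps n^{-1/2})\le C\eps+e^{-cn}\qquad\text{for all }\eps\ge0,
\end{equation}
with $C,c>0$ depending on $\zeta$. This leaves open whether the hypotheses on $\zeta$ are needed, and what the probability actually is. We answer both questions.

Let $\Sine_1$ be the bulk scaling limit of the eigenvalues of the Gaussian Orthogonal Ensemble, normalized to have intensity $1/\pi$, and put
\[ F(\eps):=\P\big(\Sine_1\text{ has a point in }[-\eps,\eps]\big). \]

\begin{theorem}\label{thm:main}
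Let $\zeta$ be any real random variable with variance $1$ and let $A\sim\Sym_n(\zeta)$. There are a constant $c>0$ and a sequence $r_n\to0$, depending only on $\zeta$, so that for all $\eps\ge0$,
\[ \big|\P(\smin(A)\le\eps n^{-1/2})-F(\eps)\big|\le r_nF(\eps)+2e^{-cn}. \]
Here $F(\eps)=2\eps/\pi+O(\eps^{3/2})$.
\end{theorem}

Thus the lower tail of $\smin(A)$ is universal, up to a factor $1+o(1)$, from constant $\eps$ down to exponentially small $\eps$. An exponential error is unavoidable when $\zeta$ has an atom, since two rows may coincide. In particular we obtain the following sharp form of \eqref{eq:CJMS}.

\begin{corollary}\label{cor:ST}
Let $\zeta$ have variance $1$ and let $A\sim\Sym_n(\zeta)$. There is $c=c(\zeta)>0$ so that, uniformly in $\eps\ge0$,
\[ \P(\smin(A)\le\eps n^{-1/2})\le\big(\tfrac2\pi+o(1)\big)\eps+e^{-cn}, \]
and $2/\pi$ cannot be replaced by a smaller number. Moreover, $\P(\smin(A)\le\eps n^{-1/2})\le\eps+e^{-cn}$ for all $n\ge1$ and all $\eps\ge0$.
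\end{corollary}

We do not determine the best value of $c$, and our proof gives no rate for $r_n$.

\subsection{Eigenvalues in short intervals}
Theorem~\ref{thm:main} follows from two results which hold throughout the bulk of the spectrum. Let $\rsc(E)=\frac1{2\pi}\sqrt{4-E^2}$ and let $\cN_M(I)$ be the number of eigenvalues of a matrix $M$ in a set $I$.

\begin{theorem}\label{thm:dos}
Let $\zeta$ have variance $1$, let $A\sim\Sym_n(\zeta)$ and let $\kappa\in(0,1)$. There is $c=c(\zeta,\kappa)>0$ so that, uniformly over intervals $I\subseteq[-2+\kappa,2-\kappa]$,
\begin{align}
\E\,\cN_{A/\sqrt n}(I)&=(1+o(1))\,n\int_I\rsc+O(e^{-cn}),\label{eq:dos1}\\
\P\big(\cN_{A/\sqrt n}(I)\ge1\big)&=(1+o(1))\,n\int_I\rsc+O\big((n|I|)^{3/2}+e^{-cn}\big).\label{eq:dos2}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:univ}
Let $\zeta$ have variance $1$, let $A\sim\Sym_n(\zeta)$ have eigenvalues $\lambda_1,\dots,\lambda_n$, and fix $E\in(-2,2)$. Then the point process $\{\pi\rsc(E)\sqrt n\,(\lambda_k-E\sqrt n)\}_{k\le n}$ converges in distribution to $\Sine_1$ in the vague topology.
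\end{theorem}

The last step in the proof of Theorem~\ref{thm:univ} is the recent characterization of $\Sine_1$ by Bourgade and Huang \cite{BH}. The proofs of Theorem~\ref{thm:dos} and Corollary~\ref{cor:ST} do not use that characterization.

We prove Theorems~\ref{thm:main}, \ref{thm:dos} and \ref{thm:univ} with the diagonal entries drawn independently from any fixed law of finite variance, not necessarily that of $\zeta$. They therefore apply to the adjacency matrix of $G(n,p)$, divided by $\sqrt{p(1-p)}$, for each fixed $p\in(0,1)$.

\subsection{History of the problem}
For matrices with $n^2$ independent entries, Edelman \cite{Edelman} found the law of $\smin$ in the gaussian case, and Spielman and Teng \cite{ST} conjectured the bound $\eps+e^{-cn}$ for random signs. Rudelson and Vershynin \cite{RV} proved the bound $C\eps+e^{-cn}$ for subgaussian entries. Their theorem was later improved in two separate directions. Rebrova and Tikhomirov \cite{RT} showed that a finite variance suffices, while Sah, Sahasrabudhe and Sawhney \cite{SSS} reduced $C$ to $1+o(1)$ for subgaussian entries. For the original conjecture on signs, see the recent preprints \cite{HC,Gong}.

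For symmetric matrices, Costello, Tao and Vu \cite{CTV} proved invertibility with high probability. Quantitative bounds were given by Nguyen \cite{Nguyen}, Vershynin \cite{Vershynin} and Jain, Sah and Sawhney \cite{JSS}, before the exponential singularity bound of \cite{CJMS2} led to \eqref{eq:CJMS}. Since then, Han has studied joint small ball estimates at several energies \cite{Han1}, and has obtained bounds with polynomial losses for entries with finite variance and bounded density \cite{Han2}. In the case $\eps=0$, Liang, Yu and Yu \cite{LYY} proved an exponential bound with no moment assumption, and the sharp exponential rate for signs is the subject of \cite{OAI}. As far as we know, \eqref{eq:CJMS} was not known under a finite variance assumption, and the sharp constant at exponentially small scales was not known even for random signs.

For fixed $\eps$, the limit $F(\eps)$ comes from fixed energy universality. This was proved by Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}, and Aggarwal \cite{Aggarwal} reduced the hypothesis to a finite moment of any order greater than $2$. Theorem~\ref{thm:univ} reaches the endpoint. The closest predecessors of Theorem~\ref{thm:dos} are the Wegner estimate of Erd\H{o}s, Schlein and Yau \cite{ESY} and the theorem of Maltsev and Schlein \cite{MS}, who found the averaged density of states on arbitrarily short intervals for complex Hermitian matrices. Both need the entries to have a smooth density.

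\section{Proof sketch}

\subsection{A local limit theorem for the Schur complement}
Add exponentially small gaussian noise to the diagonal of $A$, divide by $\sqrt n$, and call the result $H$. Let $\widehat H$ be the minor obtained by deleting the first row and column, and let $Y$ be the first column without its diagonal entry. By Wegner's spectral averaging \cite{Wegner}, the averaged density of states $\rho_n(E)$ is \emph{exactly} the density at $0$ of the Schur complement
\[ S(E)=H_{11}-E-\langle(\widehat H-E)^{-1}Y,Y\rangle. \]
We use this identity in place of the geometric reduction in \cite{CJMS}, which loses a constant factor. We then show that the characteristic function of $S(E)$ has uniformly integrable tails. It follows that $\rho_n$ is bounded, and is nearly constant on intervals of length $o(1/n)$. As in \cite{MS}, it then remains to identify $\rho_n$ at the scale $1/n$.

\subsection{The three inputs}
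After decoupling, the characteristic function of $S(E)$ is controlled by the arithmetic structure and the length of a vector $(\widehat H-E)^{-1}w$.

The first input says that this vector has no arithmetic structure. For subgaussian entries this is the role of the master quasirandomness theorem of \cite{CJMS}. We keep three ideas from \cite{CJMS,CJMS2}: comparison with a lazy off-diagonal block, averaging over the vector (which goes back to Tikhomirov \cite{TikhAnn}), and approximate negative correlation. However, we replace nets on the sphere by a volume computation, and we prove the negative correlation estimate by interpolating between two easy bounds. The resulting argument is short and needs only an exponential bound on the operator norm.

The second input, which bounds the length from below, is a local semicircle law down to the scale $1/n$. With a finite variance, a single row satisfies only a weak law of large numbers. We obtain a rapidly decaying failure probability by removing many rows at once and treating the atypical ones as a perturbation of low rank.

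The third input is the family of microscopic loop equations, which we derive using the zero-bias transform. An argument of Mermin--Wagner type shows that they force the density at scale $1/n$ to be constant. By \cite{BH}, they also give Theorem~\ref{thm:univ}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains preliminaries. The three inputs are proved in Sections~\ref{sec:quasi}, \ref{sec:local} and \ref{sec:loop}. We combine them in Section~\ref{sec:decouple} and deduce the main results in Section~\ref{sec:final}.

\section{Definitions and preliminaries}\label{sec:prelim}

Fix $\zeta$ with variance $1$, mean $\mu$ and characteristic function $\varphi(t)=\E e^{it\zeta}$. Fix also $K_0\ge\E\zeta^2$ and $\kappa\in(0,1)$. Call a random symmetric matrix $A$ \emph{admissible} if $(A_{ij})_{i\le j}$ are independent, the off-diagonal entries are copies of $\zeta$, and the diagonal entries have a common law with second moment at most $K_0$. The diagonal law may depend on $n$.

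Constants $C,c>0$ may depend on $\zeta,K_0,\kappa$ and may change from line to line. All estimates are uniform over admissible matrices, and $n$ is assumed to be large. Since $\kappa$ is arbitrary, we may use any estimate already proved with a smaller value of $\kappa$. We write $\|\cdot\|$ for the Euclidean and operator norms, $x_D$ for the restriction of a vector to $D$, and $\one$ for the all-ones vector.

\subsection{A lazy variable}
Let $\zeta'$ be an independent copy of $\zeta$. As $\E(\zeta-\zeta')^2=2$, there is a $K$ for which $1\le|\zeta-\zeta'|\le K$ with positive probability. Let $\xi$ be the product of $(\zeta-\zeta')\one\{1\le|\zeta-\zeta'|\le K\}$ and an independent Bernoulli variable of mean $1/4$. Define
\[ \psi(t):=\E(1-\cos t\xi),\qquad \Psi(x):=\sum_j\psi(x_j). \]
Then $1-\psi$ is the characteristic function of $\xi$. The function $\Psi$ plays the part of the squared distance to the integer lattice.

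\begin{fact}\label{fact:psi}
There is $a\in(0,1)$ so that the following hold.
\begin{enumerate}
\item $|\varphi|\le1-\psi\le e^{-\psi}$.
\item $\psi(t)\le t^2/4$ for all $t$, and $\psi(t)\ge at^2$ for $|t|\le a$.
\item $\Psi(x)/2-\|y\|^2/4\le\Psi(x+y)\le2\Psi(x)+\|y\|^2/2$.
\item $\int_{-L}^Le^{-\psi(t)/\alpha}\,dt\le C\sqrt\alpha\,L$ for all $L\ge a$ and $\alpha\in(0,1)$.
\end{enumerate}
\end{fact}

\begin{proof}
We have $|\varphi(t)|^2=\E\cos t(\zeta-\zeta')\le1-4\psi(t)$, which gives (1). Part (2) holds as $0<\E\xi^2\le1/2$ and $|\xi|\le K$. Part (3) follows from (2) and the inequality $\psi(s+t)\le2\psi(s)+2\psi(t)$. For (4), put $p=\P(\xi\ne0)$. By Jensen's inequality, $e^{-\psi(t)/\alpha}\le\E[e^{-p(1-\cos t\xi)/\alpha}\mid\xi\ne0]$. For fixed $\xi\neq0$, the function of $t$ inside the expectation has period at most $2\pi$ and average $O(\sqrt\alpha)$ over a period.
\end{proof}

\subsection{A small ball estimate}
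We use the geometric Brascamp--Lieb inequality \cite{Ball} in the following form. If $u_j$ are unit vectors, $w_j>0$, $\sum_jw_ju_ju_j^T\le I$, and $g$ is a standard gaussian vector, then
\[ \E\prod_jf_j(\langle g,u_j\rangle)^{w_j}\le\prod_j\big(\E f_j(g_1)\big)^{w_j} \]
for all measurable $f_j\ge0$. Its use for small ball probabilities follows \cite{RVsmall}.

\begin{lemma}\label{lem:smallball}
There is $c_0>0$ so that the following holds. Let $X$ have independent coordinates whose characteristic functions satisfy $|\varphi_j(t)|\le e^{-at^2}$ for $|t|\le a$. Then for every real symmetric matrix $0\le W\le I$,
\[ \E\,e^{-\langle WX,X\rangle/2}\le e^{-c_0\Tr W}. \]
\end{lemma}

\begin{proof}
The left-hand side equals $\E_g\prod_j\varphi_j(\langle g,W^{1/2}e_j\rangle)$. Omit the indices with $W_{jj}=0$ and apply the inequality above with $w_j=W_{jj}$, $u_j=W^{1/2}e_j/\sqrt{w_j}$ and $f_j(t)=|\varphi_j(\sqrt{w_j}\,t)|^{1/w_j}$. We have $f_j\le1$ everywhere and $f_j(t)\le e^{-at^2}$ for $|t|\le a$, so $\E f_j(g_1)\le e^{-c_0}$.
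\end{proof}

By Fact~\ref{fact:psi}, the hypothesis holds for coordinates distributed as $\xi$, as $\zeta-\zeta'$, or as $\sum_kx_k\zeta_k$ with $\|x\|=1$ and $\zeta_k$ independent copies of $\zeta$.

\subsection{A substitute for the operator norm}
With only two moments, $\|A\|$ need not be $O(\sqrt n)$. Following Rebrova and Tikhomirov \cite{RT} and Livshyts \cite{Livshyts}, we weight the columns instead.

\begin{lemma}\label{lem:weights}
Let $B=A-\lambda I$, where $A$ is admissible and $|\lambda|\le2\sqrt n$. Put $\omega_j=\max\{1,\|Be_j\|/\sqrt n\}$. There is $C_0$ so that the event $\cE=\{\prod_j\omega_j\le e^{C_0n}\}$ has probability at least $1-e^{-n}$. On $\cE$, for every $\beta\in(0,1)$:
\begin{enumerate}
\item $\|B\|\le ne^{C_0n}$, and at most $\beta n$ columns of $B$ are longer than $e^{C_0/\beta}\sqrt n$;
\item all but $\beta n$ eigenvalues of $B$ have modulus at most $C_\beta\sqrt n$.
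\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_j=n^{-1}\sum_{i\le j}B_{ij}^2$ and $L_j=n^{-1}\sum_{i>j}B_{ij}^2$, so that $\omega_j^2\le(1+U_j)(1+L_j)$. The $U_j$ are independent with bounded means, and so are the $L_j$. Cauchy--Schwarz gives $\E\prod_j\omega_j\le C^n$, and Markov's inequality gives the bound on $\P(\cE)$. Part (1) is immediate. For (2), replace the columns longer than $e^{2C_0/\beta}\sqrt n$ by zero. This is a change of rank at most $\beta n/2$. The new matrix has Hilbert--Schmidt norm at most $e^{2C_0/\beta}n$, so at most $\beta n/2$ of its singular values exceed $C_\beta\sqrt n$.
\end{proof}

\section{Quasirandomness via volume}\label{sec:quasi}

In this section $B=A-\lambda I$, where $A$ is admissible and $|\lambda|\le2\sqrt n$. Our goal is the following theorem.

\begin{theorem}\label{thm:quasi}
There are $\gamma\in(0,1/4)$ and $c>0$ so that the following holds. Fix $J\subseteq[n]$ of size $d:=\lfloor\gamma n\rfloor$ and a vector $w\in\R^n$ supported on $J$. With probability at least $1-e^{-cn}$, every $x\in\R^n$ with $Bx\in\R w$ and $\|x\|\le e^{cn}$ satisfies
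\[ \Psi(x_{J^c})\ge c\min\{\|x\|^2,n\}. \]
\end{theorem}

A counterexample $x$ is surrounded by a set of approximate counterexamples, whose volume is easy to bound from below. We show that the expected volume of all approximate counterexamples is much smaller than this.

\subsection{Flat vectors}
Say that $x\ne0$ is \emph{flat} on $D\subseteq[n]$ if $\gamma\|x\|\le\sqrt n\,|x_j|\le\gamma^{-1}\|x\|$ for all $j\in D$. The next lemma fixes the value of $\gamma$.

We need a theorem of Tikhomirov \cite{TikhTall}: if $\zeta$ is non-constant, there are $u,v>0$ so that, for $m$ large and $k\le m/2$, an $m\times k$ matrix of independent copies of $\zeta$ has least singular value at least $u\sqrt m$ with probability at least $1-e^{-vm}$.

\begin{lemma}\label{lem:flat}
There are $\gamma\in(0,1/4)$ and $c>0$ so that, for each fixed $I\subseteq[n]$ with $|I|\ge n/2$, the following holds with probability at least $1-e^{-cn}$. Every $x\ne0$ with $(Bx)_I=0$ is flat on a set of size at least $2\gamma n$.
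\end{lemma}

\begin{proof}
Apply Tikhomirov's theorem to the blocks $B_{(I\setminus S)\times S}$ and take a union bound over $|S|\le6\beta n$, where $\beta>0$ is a small constant. With probability at least $1-e^{-cn}$ we get
\begin{equation}\label{eq:sparse}
\|(Bx')_I\|\ge\tfrac u2\sqrt n\,\|x'\|\quad\text{for all $x'$ with at most $6\beta n$ non-zero coordinates.}
\end{equation}
Assume \eqref{eq:sparse} and $\cE$, put $t=e^{C_0/\beta}$, and let $r>0$ be small. Let $x$ be a unit vector with $(Bx)_I=0$, and suppose that $|x_j|>r/\sqrt n$ for fewer than $\beta n$ indices. Let $S$ consist of these indices and those with $\|Be_j\|>t\sqrt n$, so that $|S|\le2\beta n$.

We sparsify $x$ at random, as in Maurey's empirical method. Put $x'_j=x_j$ for $j\in S$. Independently for $j\notin S$, let $x'_j=x_j/\beta$ with probability $\beta$ and $x_j'=0$ otherwise. Then
\[ \E|\mathrm{supp}(x')\setminus S|\le\beta n,\qquad\E\|x'-x\|^2\le r^2/\beta,\qquad\E\|B(x'-x)\|^2\le t^2r^2n/\beta. \]
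For some outcome, each of these three quantities is at most four times the stated bound. Then \eqref{eq:sparse} gives $\frac u2(1-2r/\sqrt\beta)\le2tr/\sqrt\beta$, which is false if $r$ is a sufficiently small constant.

Hence at least $\beta n$ coordinates of $x$ exceed $r/\sqrt n$ in modulus. At most $\gamma^2n$ exceed $\gamma^{-1}/\sqrt n$, so we may take $\gamma=\min\{r,\beta/3\}$.
\end{proof}

Put $r_0=a\gamma$ and $c_1=a\gamma^3/2$. If $x$ is flat on $D$ and $|D|=d$, then Fact~\ref{fact:psi}(2) gives
\begin{equation}\label{eq:short}
\Psi(x_D)\ge c_1\|x\|^2\qquad\text{whenever }\|x\|\le r_0\sqrt n.
\end{equation}

\subsection{Approximate negative correlation}
Let $\alpha\in(0,c_1r_0^2)$ be a small constant, to be chosen at the end of the section. \emph{Until that choice, all constants are independent of $\alpha$.} For $D\subseteq[n]$ of size $d$ and $R\ge r_0\sqrt n$, put
\[ \tau:=\sqrt{\alpha n},\qquad N:=R/\tau\ge1. \]
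Let $\Sigma_{D,R}$ be the set of $y\in\R^D$ such that
\[ \|y\|_\infty\le\frac{3R}{\gamma\sqrt n},\qquad\Psi(y)\le3\alpha n,\qquad\Psi(ty)\ge\tfrac14\min\{c_1t^2R^2,\alpha n\}\ \text{ for all }|t|\le1. \]
These are the vectors which are structured, but whose shorter multiples are not much more structured; compare the least common denominator of \cite{RV}. Since $\one\{\Psi(y)\le3\alpha n\}\le e^{3n-\Psi(y)/\alpha}$, Fact~\ref{fact:psi}(4) gives
\begin{equation}\label{eq:volSigma}
\mathrm{vol}(\Sigma_{D,R})\le C^n\alpha^{d/2}(R/\sqrt n)^d.
\end{equation}
The next lemma is a version of the negative correlation theorem of \cite{CJMS2,CJMS}.

\begin{lemma}\label{lem:negcor}
There is $c_2\in(0,1)$ so that the following holds. Let $y\in\Sigma_{D,R}$, where $N\le e^{c_2\alpha n}$. Let $Z\in\R^D$ have independent coordinates distributed as $\xi$, and let $\Pi$ be an orthogonal projection on $\R^D$ of rank $j\ge0$. Then
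\[ \E\Big[e^{-\langle Z,y\rangle^2/(2\tau^2)}\,\one\{\|\Pi Z\|^2\le c_2j\}\Big]\le CN^{-1}e^{-c_2j}. \]
\end{lemma}

\begin{proof}
Let $h$ be a standard gaussian vector in the range of $\Pi$, and define
\[ f(t):=\E_Z\,e^{it\langle Z,y\rangle-\|\Pi Z\|^2/2}=\E_h\prod_{k\in D}\big(1-\psi(ty_k+h_k)\big)\ge0. \]
By the first expression and Lemma~\ref{lem:smallball}, $f(t)\le f(0)\le e^{-c_0j}$. By the second expression and Fact~\ref{fact:psi}(3),
\[ f(t)\le e^{-\Psi(ty)/2}\,\E e^{\|h\|^2/4}=2^{j/2}e^{-\Psi(ty)/2}. \]
Take a geometric mean of these bounds, with a small constant weight on the second. This gives $f(t)\le e^{-c'j-c'\Psi(ty)}$ for some $c'\in(0,1)$. So, for a standard gaussian $g$,
\[ \E_Z\,e^{-\langle Z,y\rangle^2/(2\tau^2)-\|\Pi Z\|^2/2}=\E_gf(g/\tau)\le e^{-c'j}\Big(\E e^{-c'c_1N^2g^2/4}+e^{-c'\alpha n/4}+\P(|g|>\tau)\Big). \]
Take $c_2=c'/4$. Then the bracket is at most $C/N$. The lemma follows, since the indicator is at most $e^{c_2j/2-\|\Pi Z\|^2/2}$.
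\end{proof}

\subsection{The expected volume}
We write vectors of $\R^n$ as $(y,u)$, with $y\in\R^D$ and $u\in\R^{D^c}$.

\begin{lemma}\label{lem:volume}
If $y\in\Sigma_{D,R}$, $N\le e^{c_2\alpha n}$ and $b\in\R^n$, then
\[ \int_{\|u\|\le3R}\E\,e^{-\|B(y,u)-b\|^2/(2\tau^2)}\,du\le C^n(R/\sqrt n)^{n-d}N^{-n}. \]
\end{lemma}

\begin{proof}
Let $\Xi$ be a $D^c\times D$ matrix of independent copies of $\xi$, and let $g\in\R^n$ be standard gaussian. We use $e^{-\|v\|^2/2}=\E e^{i\langle g,v\rangle}$, keep only the characteristic functions of the entries of $B_{D^c\times D}$, and apply Fact~\ref{fact:psi}(1). This gives
\[ \E\,e^{-\|B(y,u)-b\|^2/(2\tau^2)}\le\E_g\prod_{k\notin D,\,l\in D}\Big(1-\psi\Big(\frac{g_ky_l+g_lu_k}{\tau}\Big)\Big)=\E\,e^{-(\|\Xi y\|^2+\|\Xi^Tu\|^2)/(2\tau^2)}. \]
Now bound $\one\{\|u\|\le3R\}\le e^{5n-n\|u\|^2/(2R^2)}$ and compute the gaussian integral in $u$. We see that it suffices to prove
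\begin{equation}\label{eq:det}
\E\Big[e^{-\|\Xi y\|^2/(2\tau^2)}\det\big(I+\tfrac{N^2}n\Xi\Xi^T\big)^{-1/2}\Big]\le C^nN^{-n}.
\end{equation}

Expose the rows $Z_1,\dots,Z_{n-d}$ of $\Xi$ in order. Let $\Pi_i$ be the projection onto the orthogonal complement of the rows selected before step $i$, and \emph{select} $Z_i$ if $\|\Pi_iZ_i\|^2>c_2\operatorname{rank}\Pi_i$. Each selection lowers the rank by one. Fix a set $Q$ of $d-k$ indices, where $0\le k\le d$, and consider the event $\cA_Q$ that $Q$ is the set of selected indices.

On $\cA_Q$, the determinant in \eqref{eq:det} is at least the principal minor of $\frac{N^2}n\Xi\Xi^T$ indexed by $Q$. By Gram--Schmidt, this minor is at least
\[ \Big(\frac{c_2N^2}n\Big)^{d-k}\frac{d!}{k!}\ge C^{-n}N^{2(d-k)}, \]
where we used $d!/k!\ge(d-k)!\ge e^{-n}n^{d-k}$.

Next we integrate out the rows one at a time, starting with the last. For a row in $Q$ we use Lemma~\ref{lem:negcor} with $j=0$. For a row outside $Q$ we use it with $\Pi=\Pi_i$, whose rank is at least $k$. There are at least $n-2d\ge n/2$ rows outside $Q$, so
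\[ \E\big[e^{-\|\Xi y\|^2/(2\tau^2)}\one_{\cA_Q}\big]\le(C/N)^{n-d}e^{-c_2kn/2}. \]
Thus $\cA_Q$ contributes at most $C^nN^{-n}(Ne^{-c_2n/2})^k\le C^nN^{-n}$ to \eqref{eq:det}. There are at most $2^n$ choices of $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quasi}}
Define the random variable
\[ \cV_{D,R,b}:=\int_{\Sigma_{D,R}}\int_{\|u\|\le3R}e^{-\|B(y,u)-b\|^2/(2\tau^2)}\,du\,dy. \]
Note that $R/(N\sqrt n)=\sqrt\alpha$, and that $N\le R$ for large $n$. By \eqref{eq:volSigma} and Lemma~\ref{lem:volume},
\begin{equation}\label{eq:EV}
\E\,\cV_{D,R,b}\le C^n\alpha^{(n+d)/2}\qquad\text{for }r_0\sqrt n\le R\le e^{c_2\alpha n}.
\end{equation}

Assume $\cE$ and the event of Lemma~\ref{lem:flat} with $I=J^c$. Suppose that some $x$ with $Bx\in\R w$ and $\|x\|\le e^{c_2\alpha n}$ has $\Psi(x_{J^c})<\min\{c_1\|x\|^2,\alpha n\}$. Since $(Bx)_{J^c}=0$, the vector $x$ is flat on some $D\subseteq J^c$ of size $d$. By \eqref{eq:short} we have $\|x\|>r_0\sqrt n$.

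Replace $x$ by its shortest positive multiple satisfying $\|x\|\ge r_0\sqrt n$ and $\Psi(x_D)\le\alpha n$. Choose $R=2^kr_0\sqrt n$, with $k\ge0$ an integer, so that $R\le\|x\|<2R$. By minimality and \eqref{eq:short},
\begin{equation}\label{eq:minimal}
\Psi(tx_D)\ge\min\{c_1t^2R^2,\alpha n\}\qquad\text{for }|t|\le1.
\end{equation}
Let $b$ be an integer multiple of $w/\|w\|$ with $\|Bx-b\|\le1$, taking $b=0$ if $w=0$. By Lemma~\ref{lem:weights}(1), the triple $(D,R,b)$ belongs to a deterministic set of size at most $C^n$.

Consider $h$ in the box $\prod_j[-\sqrt\alpha/\omega_j,\sqrt\alpha/\omega_j]$, which has volume at least $e^{-C_0n}\alpha^{n/2}$. We have $\|h\|_\infty\le\sqrt\alpha$ and $\|h\|^2\le\alpha n\le c_1R^2$. So $\|x+h\|\le3R$, and Fact~\ref{fact:psi}(3) together with \eqref{eq:minimal} shows that $(x+h)_D\in\Sigma_{D,R}$. If $h$ is uniform in the box, then
\[ \E_h\|Bh\|^2=\sum_j\frac{\alpha\|Be_j\|^2}{3\omega_j^2}\le\frac{\tau^2n}3. \]
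Hence $\|B(x+h)-b\|\le2\tau\sqrt n$ on at least two thirds of the box, and so $\cV_{D,R,b}\ge C^{-n}\alpha^{n/2}$.

By \eqref{eq:EV}, Markov's inequality and a union bound, the probability that this happens for some triple is at most $C^n\alpha^{d/2}$. Here $C$ does not depend on $\alpha$ and $d=\lfloor\gamma n\rfloor$. We now choose $\alpha$ so small that this bound is at most $e^{-n}$. \qed

\section{The local semicircle law}\label{sec:local}

Let $A$ be admissible and put $H=A/\sqrt n$. For $z=E+i\eta$ write
\[ G(z)=(H-z)^{-1},\qquad s(z)=\frac1n\Tr G(z),\qquad\Lambda(z)=\frac1n\sum_j|G_{jj}(z)-m(z)|. \]
Here $m$ is the Stieltjes transform of $\rsc$, so $m^2+zm+1=0$. For $|E|\le2-\kappa$ and $0<\eta\le1$ we have $|m|\le1$ and $\Im m\ge b_0$, for a constant $b_0>0$. In this section $|E|\le2-\kappa$ and $N:=n\eta$.

\begin{theorem}\label{thm:local}
For each $\vartheta>0$ there is $C_\vartheta$ so that, for $1/n\le\eta\le1$,
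\[ \P(\Lambda(z)>\vartheta)\le C_\vartheta\exp(-N^{1/9}). \]
\end{theorem}

We follow the usual scheme of a self-consistent equation and an induction on scales; see \cite{ESY,BGK}. The step which accommodates heavy tails is Lemma~\ref{lem:onestep}.

\subsection{Blocks of the resolvent}
For $T\subseteq[n]$ of size $k$, let $G^{(T)}$ be the resolvent of the minor $H_{T^c\times T^c}$. Put $s_T=n^{-1}\Tr G^{(T)}$ and $Y=H_{T^c\times T}$. If we pad $G^{(T)}$ with zeros, then $G-G^{(T)}$ has rank at most $k$ and norm at most $2/\eta$. Therefore
\begin{equation}\label{eq:rank}
|s-s_T|\le\frac1n\sum_j|G_{jj}-G^{(T)}_{jj}|\le\frac{2k}N.
\end{equation}
Schur's formula reads $G_{T\times T}=(H_{T\times T}-z-Y^TG^{(T)}Y)^{-1}$. Taking imaginary parts inside the bracket, we get
\begin{equation}\label{eq:MT}
\|G_{T\times T}(z)\|\le M_T(z):=\big\|\big(\eta I+Y^T(\Im G^{(T)})Y\big)^{-1}\big\|\le1/\eta.
\end{equation}
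Note that $M_T$ does not depend on $H_{T\times T}$. We also have that
\begin{equation}\label{eq:mono}
\eta\,\Im s,\qquad\eta\,|G_{jj}|\qquad\text{are nondecreasing in }\eta.
\end{equation}
The first claim follows from the spectral theorem and the second from $|\partial_\eta G_{jj}|\le\Im G_{jj}/\eta$. Moreover $\eta^{-1}\Im G^{(T)}$ is nonincreasing in $\eta$ as a quadratic form, so
\begin{equation}\label{eq:monoM}
M_T(E+i\eta)\le t\,M_T(E+it\eta)\qquad\text{for }t\ge1.
\end{equation}

\begin{lemma}\label{lem:block}
For each $b>0$ there is $C_b\ge1$ so that, if $N\ge1$ and $1\le k\le2N^{1/8}$, then
\[ \P\big(\Im s(z)\ge b\text{ and }M_T(z)>C_b\big)\le C_b\exp(-N^{1/8}). \]
\end{lemma}

\begin{proof}
We may assume $N$ is large in terms of $b$. The matrix $W=\eta\Im G^{(T)}$ satisfies $0\le W\le I$. If $\Im s\ge b$, then \eqref{eq:rank} gives $\Tr W\ge bN/2+1$. Condition on a minor with this property.

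Choose $0\le W'\le W$ with $W'\one=0$ and $\Tr W'=bN/2$. For instance, take a multiple of $W^{1/2}\Pi W^{1/2}$, where $\Pi$ projects onto the orthogonal complement of $W^{1/2}\one$. Put $L=(W')^{1/2}A_{T^c\times T}$. Then $Y^T(\Im G^{(T)})Y\ge L^TL/N$, so it suffices to show that $\|Lx\|\ge c\sqrt N$ for all unit $x\in\R^T$.

For a fixed unit vector $x$, Lemma~\ref{lem:smallball} gives $\P(\|Lx\|^2\le c_0bN/2)\le e^{-c_0bN/4}$. Since $W'\one=0$, we have $\E\|L\|_{\HS}^2=kbN/2$. So $\|L\|\le\sqrt N\exp(N^{1/8})$ outside an event of probability $C\exp(-N^{1/8})$. Now take a union bound over a net of the sphere with mesh $\exp(-2N^{1/8})$, which may be chosen of size $\exp(O(N^{1/4}))$.
\end{proof}

\subsection{The self-consistent equation}
For $T\subseteq[n]$ put $\Delta_T=|T|^{-1}\sum_{j\in T}|G_{jj}+(z+s)^{-1}|$.

\begin{lemma}\label{lem:onestep}
Suppose that $\mu=0$. Let $b,\vartheta\in(0,1)$ and $1/n\le\eta\le1$. Let $\cA(\eta)$ be the event that $n^{-1}\sum_j|G_{jj}(z)|\le1/b$ and that $\Im s(E+i\eta')\ge b$ for all $\eta'\in[\eta,1]$. Then
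\[ \P\big(\cA(\eta)\text{ and }\Delta_{[n]}>\vartheta\big)\le C_{b,\vartheta}\exp(-N^{1/8}/2). \]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $b$. Let $r>0$ be small in terms of $b,\vartheta$, and assume that $N$ is large in terms of $r$. Note that $n\ge N$. Take $k=\lceil N^{1/8}\rceil$ and $T=[k]$, and write
\[ G_{T\times T}=(R-z-s_T)^{-1},\qquad R:=H_{T\times T}-Y^TG^{(T)}Y+s_TI. \]
We first show that $R$ is the sum of a small matrix and a matrix of low rank.

By \eqref{eq:rank}, the event $\cA(\eta)$ implies $n^{-1}\sum_j|G^{(T)}_{jj}|\le2/b$. Condition on a minor with this property. Then $n^{-2}\|G^{(T)}\|_{\HS}^2=\Im s_T/N\le C/N$. Writing $Y_j$ for the columns of $Y$, we have for distinct $j,l\in T$,
\[ \E\,n^{-1}\|G^{(T)}Y_j\|^2\le C/N,\qquad\E\big[|R_{jl}|^2\,\big|\,Y_l\big]=n^{-1}+n^{-1}\|G^{(T)}Y_l\|^2. \]
Also,
\[ R_{jj}=H_{jj}-\frac1n\sum_{p\ne q}A_{pj}A_{qj}G^{(T)}_{pq}-\frac1n\sum_p(A_{pj}^2-1)G^{(T)}_{pp}, \]
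with $p,q$ ranging over $T^c$. The first two terms have second moment $O(1/N)$. Truncating $\zeta$ at height $t$ shows that the third has $L^1$ norm at most $Ct^2N^{-1/2}+C\,\E[\zeta^2\one\{|\zeta|>t\}]$. Hence $\E|R_{jj}|\to0$ as $N\to\infty$, uniformly in the minor.

Go through $j=1,\dots,k$, exposing $Y_j$ and $(H_{jl})_{l\le j}$ at step $j$. \emph{Accept} $j$ if
\[ |R_{jj}|\le r,\qquad n^{-1}\|G^{(T)}Y_j\|^2\le N^{-1/2},\qquad|R_{jl}|\le r/k\ \text{ for all accepted }l<j. \]
Given the past, $j$ is rejected with probability at most $\E|R_{jj}|/r+CN^{-1/2}+2k^3r^{-2}N^{-1/2}$. This is at most some $\pi_N$ with $\pi_N\to0$ as $N\to\infty$. So more than $rk$ indices are rejected with probability at most $2^k\pi_N^{rk}\le e^{-k}$. Otherwise, let $R'$ be $R$ with the rejected rows and columns replaced by zero. Then $\|R'\|\le2r$ and $\operatorname{rank}(R-R')\le2rk$.

Suppose that this holds, along with $\cA(\eta)$ and $M_T\le C_b$. Since $\Im(z+s)\ge b$, the matrix $G'=(R'-z-s_T)^{-1}$ is within $Cr$ of $-(z+s)^{-1}I$ in operator norm. The matrix $G_{T\times T}-G'$ has rank at most $2rk$ and norm at most $C$, so it has trace norm at most $Crk$. Thus $\Delta_T\le Cr\le\vartheta/2$. By Lemma~\ref{lem:block} we conclude that
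\begin{equation}\label{eq:DeltaT}
\P\big(\cA(\eta)\text{ and }\Delta_T>\vartheta/2\big)\le C\exp(-N^{1/8}).
\end{equation}

It remains to pass from $T$ to $[n]$. For $1\le t\le1/\eta$, apply \eqref{eq:monoM} and Lemma~\ref{lem:block} at height $t\eta$ to get
\[ \P\big(\cA(\eta)\text{ and }|G_{jj}(z)|>C_bt\big)\le C_b\exp(-t^{1/8}). \]
For $t>1/\eta$ this probability is zero. Hence $\E[\one_{\cA(\eta)}\Delta_T^2]\le C$, and \eqref{eq:DeltaT} with Cauchy--Schwarz gives
\[ \E\big[\one_{\cA(\eta)}(\Delta_T-\vartheta/2)_+\big]\le C\exp(-N^{1/8}/2). \]
By symmetry this holds for every $T$ of size $k$. Since $\Delta_{[n]}$ is the average of $\Delta_T$ over these sets, convexity gives the same bound for $\Delta_{[n]}$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Subtracting $\mu\one\one^T$ from $A$ changes $G$ by a matrix of rank at most one, and so changes $\Lambda$ by at most $2/N$. We may therefore assume that $\mu=0$, after enlarging $K_0$. We may also assume $\vartheta\le b_0/2$.

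On $\cA(\eta)$ we have
\[ |s-m|\,|s-1/m|=|s^2+zs+1|\le|z+s|\,\Delta_{[n]}. \]
As $\Im(s-1/m)\ge b_0$, it follows that $|s-m|\le C\Delta_{[n]}$. Since $m=-(z+m)^{-1}$, we get $\Lambda\le C\Delta_{[n]}$, with $C$ depending on $b$. So Lemma~\ref{lem:onestep} gives
\begin{equation}\label{eq:step}
\P\big(\cA(\eta)\text{ and }\Lambda(E+i\eta)>\vartheta\big)\le C_{b,\vartheta}\exp\big(-(n\eta)^{1/8}/2\big).
\end{equation}

Let $\eta_l=\min\{2^l\eta,1\}$ for $0\le l\le L$, where $L$ is the first index with $\eta_L=1$. Take $b\le b_0/4$ to be a small constant. By Lemma~\ref{lem:weights}(2) with $\beta=1/2$, the event $\cA(1)$ has probability at least $1-e^{-n}$. If $l<L$ and $\Lambda(E+i\eta_{l'})\le\vartheta$ for all $l'>l$, then $\cA(\eta_l)$ holds. Indeed, \eqref{eq:mono} gives $n^{-1}\sum_j|G_{jj}(E+i\eta_l)|\le2(1+\vartheta)\le4$. Also $\eta^{-1}\Im s$ is nonincreasing in $\eta$, so lowering the height by a factor of at most $2$ lowers $\Im s$ by a factor of at most $2$. Hence $\Im s\ge b_0/4$ at all heights in $[\eta_l,1]$. The theorem follows by summing \eqref{eq:step} over the heights $\eta_l$.
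\end{proof}

\begin{corollary}\label{cor:moments}
Let $1\le|T|\le2$, $p\ge1$ and $\eta>0$. Then $M_T(z)$, $s(z)$ and $s_T(z)$ have $L^p$ norm at most $C_p(1+1/N)$.
\end{corollary}

\begin{proof}
Suppose $\eta\ge1/n$ and put $b=b_0/2$. For $1\le t\le1/\eta$, apply \eqref{eq:monoM}, and then Lemma~\ref{lem:block} and Theorem~\ref{thm:local} at height $t\eta$. This gives $\P(M_T(z)>C_bt)\le C\exp(-t^{1/9})$. For $t>1/\eta$ the probability is zero. The case $\eta<1/n$ follows from \eqref{eq:monoM}. The bounds for $s$ and $s_T$ follow from \eqref{eq:MT} and \eqref{eq:rank}.
\end{proof}

\section{Loop equations (and the proof of Theorem~\ref{thm:univ})}\label{sec:loop}

We keep the notation of Section~\ref{sec:local} and let $E=E_n$ be any sequence with $|E|\le2-\kappa$. Put $x_k=n(\lambda_k(H)-E)$. For $w,v\in\C\setminus\R$ define
\[ s_n(w):=s(E+w/n)=\sum_k\frac1{x_k-w},\qquad P(w):=1+Es_n(w)+s_n(w)^2+s_n'(w), \]
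and
\begin{equation}\label{eq:Gamma}
\Gamma(w,v):=\sum_k\frac1{(x_k-w)(x_k-v)^2}=\partial_v\frac{s_n(w)-s_n(v)}{w-v}=\frac{s_n(w)-s_n(v)}{(w-v)^2}-\frac{s_n'(v)}{w-v}.
\end{equation}
For $|\Re w|\le\kappa n/2$, Corollary~\ref{cor:moments} gives the first of the bounds
\begin{equation}\label{eq:snmoments}
\|s_n(w)\|_{L^p}\le C_p\big(1+|\Im w|^{-1}\big),\qquad|s_n^{(j)}(w)|\le j!\,|\Im w|^{-j}|s_n(w)|.
\end{equation}
The second follows by differentiating the sum. The main result of this section is the following.

\begin{lemma}\label{lem:loop}
Fix $p\ge0$. Uniformly for $w,v_1,\dots,v_p$ in a compact subset of $\C\setminus\R$,
\[ \E\Big[P(w)\prod_{l=1}^ps_n(v_l)+2\sum_{l=1}^p\Gamma(w,v_l)\prod_{l'\ne l}s_n(v_{l'})\Big]=o(1). \]
\end{lemma}

In place of a cumulant expansion we use the zero-bias transform of Goldstein and Reinert \cite{GR}. If $\zeta^\circ=\zeta-\mu$ and $\zeta^*$ has density $t\mapsto\E[\zeta^\circ\one\{\zeta^\circ>t\}]$, then
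\begin{equation}\label{eq:zerobias}
\E[\zeta^\circ f(\zeta^\circ)]=\E f'(\zeta^*)
\end{equation}
for every $f\in C^1(\R)$ with bounded derivative. This identity needs only a finite variance.

\begin{proof}
Write $z=E+w/n$, $z_l=E+v_l/n$, $G=G(z)$ and $\Phi=\prod_ls_n(v_l)$. Let $u=\one/\sqrt n$ and $H^\circ=H-\mu\sqrt n\,uu^T$. Then
\begin{equation}\label{eq:SD}
1+zs_n(w)=\frac1n\Tr HG=\frac\mu{\sqrt n}u^TGu+\frac1n\sum_iH^\circ_{ii}G_{ii}+\frac1n\sum_{i\ne j}H^\circ_{ij}G_{ij}.
\end{equation}
We multiply by $\Phi$, which has bounded moments of all orders, and take expectations. The second term on the right contributes $O(n^{-1/2})$ by H\"older's inequality.

For the first term, suppose $\mu\ne0$ and let $U=1+\|H^\circ u\|$, so that $\E U^2\le C$. We have $(\mu\sqrt n-z)Gu=u-GH^\circ u$ and $\|G\|\le Cn$. Hence $\|Gu\|\le C\sqrt n\,U$. Multiplying the same identity by $u^T$ then gives $|u^TGu|\le CU^2$. So
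\[ n^{-1/2}|u^TGu|\le C\min\{U,n^{-1/2}U^2\}\le Cn^{-1/4}U^{3/2}, \]
and the first term contributes $O(n^{-1/4})$, again by H\"older's inequality.

For the third term, define for all $i,j$
\[ \cD_{ij}(H):=-(G_{ii}G_{jj}+G_{ij}^2)\Phi-2G_{ij}\sum_l\frac{(G(z_l)^2)_{ij}}n\prod_{l'\ne l}s_n(v_{l'}). \]
When $i\ne j$, this is the derivative of $G_{ij}\Phi$ in the variable $H_{ij}=H_{ji}$. By symmetry and \eqref{eq:zerobias}, the third term contributes $\frac{n-1}n\E\,\cD_{12}(H^*)$. Here $H^*$ is $H$ with $H_{12}=H_{21}$ replaced by $(\mu+\zeta^*)/\sqrt n$, and $\zeta^*$ is independent of $H$.

We claim that $H^*$ may be replaced by $H$. Take $T=\{1,2\}$ and let
\[ \Theta=1+\sum_{z'\in\{z,z_1,\dots,z_p\}}\big(M_T(z')+|s_T(z')|\big), \]
where $M_T(\overline{z'}):=M_T(z')$. This variable does not depend on $H_{12}$, and it has bounded moments by Corollary~\ref{cor:moments}. Whatever the value of $H_{12}$, the quantities
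\[ s(z'),\qquad G_{ij}(z'),\qquad n^{-1}(G(z')^2)_{ij}\qquad(i,j\in T) \]
are $O(\Theta)$. This follows from \eqref{eq:rank}, \eqref{eq:MT} and the identity $\|G(z')e_i\|^2=\Im G_{ii}(z')/\Im z'$. The derivative of each of these quantities in $H_{12}$ is a polynomial of degree at most two in the same quantities. Hence $\cD_{12}$ and its derivative in $H_{12}$ are both $O(\Theta^{p+3})$, and
\[ |\E\,\cD_{12}(H^*)-\E\,\cD_{12}(H)|\le C\,\E\Theta^{p+3}\cdot\E\min\{1,n^{-1/2}|\zeta^*-\zeta^\circ|\}=o(1) \]
by dominated convergence. This proves the claim.

Since $\E|\cD_{ii}|=O(1)$, symmetry now shows that the third term contributes
\[ \frac1{n^2}\sum_{i,j}\E\,\cD_{ij}(H)+o(1)=-\E\Big[(s_n(w)^2+s_n'(w))\Phi+2\sum_l\Gamma(w,v_l)\prod_{l'\ne l}s_n(v_{l'})\Big]+o(1). \]
As $z=E+O(1/n)$, the lemma follows from \eqref{eq:SD}.
\end{proof}

\subsection{The density at the microscopic scale}
We next rule out oscillations of the mean density on the scale of the eigenvalue spacing. The argument is in the spirit of Mermin and Wagner \cite{MW}: a translation which is spread over many dyadic scales has small cost. A related principle gives translation invariance for Gibbs states of the log-gas in \cite{CL}.

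\begin{lemma}\label{lem:MW}
For each fixed $t>0$ we have $\E\Im s_n(it)=\pi\rsc(E)+o(1)$.
\end{lemma}

\begin{proof}
The expression in Lemma~\ref{lem:loop} is analytic in each $v_l$, so by Cauchy's formula the lemma may be differentiated in $v_l$. Combining the cases $p=0,1,2$ gives
\[ \E[P(w)P(v)]=-2\,\E\big[(E+2s_n(v))\Gamma(w,v)+\partial_v\Gamma(w,v)\big]+o(1). \]
Put $w_j=2^ji$ and $U_j=w_jP(w_j)$. Fix $0\le j\le l$ and take $w=w_j$, $v=\overline{w_l}$, so that $|w-v|\ge2^l$. By \eqref{eq:Gamma} and \eqref{eq:snmoments}, both $\Gamma(w,v)$ and $\partial_v\Gamma(w,v)$ have $L^2$ norm at most $C4^{-l}$. Hence $|\E\,U_j\overline{U_l}|\le C2^{j-l}+o(1)$. For each fixed $L$ it follows that
\[ \E\Big|\frac1L\sum_{j=L+1}^{2L}U_j\Big|^2\le\frac CL+o(1). \]
On the other hand, fix $v\in\C\setminus\R$. For $2^j\ge2|v|$, the case $p=1$ and \eqref{eq:Gamma} give
\[ \E[U_js_n(v)]=-2w_j\E\,\Gamma(w_j,v)+o(1)=2\,\E s_n'(v)+O_v(2^{-j})+o(1). \]
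Average over $L<j\le2L$ and apply Cauchy--Schwarz. Letting $n\to\infty$ and then $L\to\infty$, we find that $\E s_n'(v)\to0$.

By \eqref{eq:snmoments} and dominated convergence, $\E s_n(it)-\E s_n(iy)\to0$ for each fixed $y>0$. Finally, Theorem~\ref{thm:local} and \eqref{eq:snmoments} show that $\limsup_n|\E\Im s_n(iy)-\pi\rsc(E)|$ tends to $0$ as $y\to\infty$.
\end{proof}

\subsection{Bulk universality}
We use the following special case of \cite[Theorem 1.9]{BH}, in which $\beta=1$.

\begin{theorem}[Bourgade--Huang]\label{thm:BH}
Let $f_n(w)=b_n+\sum_{k=1}^n(y_{n,k}-w)^{-1}$, where $b_n\in\R$ and the $y_{n,k}$ are real random variables. Suppose that for each $p\ge0$, uniformly for $w,v_1,\dots,v_p$ in compact subsets of $\C\setminus\R$,
\[ \E\Big[\big(f_n'(w)+f_n(w)^2+1\big)\prod_{l=1}^pf_n(v_l)+2\sum_{l=1}^p\partial_{v_l}\frac{f_n(w)-f_n(v_l)}{w-v_l}\prod_{l'\ne l}f_n(v_{l'})\Big]\to0. \]
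Then $\sum_k\delta_{y_{n,k}}$ converges in distribution, in the vague topology, to $\Sine_1$ with intensity $1/\pi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $q=\pi\rsc(E)$, so that $q^2+E^2/4=1$. Put
\[ f_n(w)=\frac{s_n(w/q)+E/2}q=\frac E{2q}+\sum_k\frac1{qx_k-w}. \]
Then $f_n'(w)+f_n(w)^2+1=q^{-2}P(w/q)$ and $\partial_v\frac{f_n(w)-f_n(v)}{w-v}=q^{-3}\Gamma(w/q,v/q)$. After expanding the products, the expectation in Theorem~\ref{thm:BH} is a fixed linear combination of expectations covered by Lemma~\ref{lem:loop}. So it tends to zero.
\end{proof}

\section{Decoupling and the density of states}\label{sec:decouple}

Let $A$ be admissible and let $g_1,\dots,g_n$ be independent standard gaussians, independent of $A$. For $\delta\in(0,1]$ put
\[ A^\delta:=A+\delta\operatorname{diag}(g_1,\dots,g_n),\qquad H:=A^\delta/\sqrt n. \]
The matrix $A^\delta$ is admissible with $K_0+1$ in place of $K_0$. So the preceding sections apply to it, with constants independent of $\delta$. In this section we prove the following.

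\begin{lemma}\label{lem:density}
There is $c_*>0$ so that, with $\delta=e^{-c_*n/2}$ and uniformly over intervals $I\subseteq[-2+\kappa,2-\kappa]$,
\[ \E\,\cN_H(I)=(1+o(1))\,n\int_I\rsc,\qquad\E\big[\cN_H(I)\one\{\cN_H(I)\ge2\}\big]\le C(n|I|)^{3/2}. \]
\end{lemma}

\subsection{Spectral averaging}
Let $\widehat H$ be $H$ without its first row and column, and let $X$ be the first column of $A$ without its first entry. For fixed $E\in\R$, both $H-E$ and $B:=\sqrt n(\widehat H-E)$ are almost surely invertible. Define
\[ S(E):=\frac1{G_{11}(E)}=H_{11}-q(E),\qquad q(E):=E+n^{-1/2}\langle B^{-1}X,X\rangle. \]
Given $\widehat H$, the variable $S(E)$ contains an independent gaussian summand of variance $\delta^2/n$. It therefore has a continuous conditional density, whose value at $0$ is
\begin{equation}\label{eq:p}
p(E):=\frac1{2\pi}\int_\R\E\big[e^{i\theta S(E)}\,\big|\,\widehat H\big]\,d\theta\ \le\ \frac{\sqrt n}\delta.
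\end{equation}
Put $\rho_n(E):=\E\,p(E)$, and let $\nu$ be the spectral measure of $H$ at $e_1$.

\begin{fact}\label{fact:averaging}
For every interval $I$ we have $\E[\nu(I)\mid\widehat H]=\int_Ip$ and $\E\,\cN_H(I)=n\int_I\rho_n$.
\end{fact}

\begin{proof}
Fix $\widehat H$ and $X$. Then $q$ is a rational function with $q'\ge1$ between its real poles, and $\int(\lambda-z)^{-1}d\nu(\lambda)=(H_{11}-q(z))^{-1}$. So $\nu$ places mass $1/q'(E)$ at each solution of $q(E)=H_{11}$. If $f$ is the density of $H_{11}$, a change of variables gives $\E_{H_{11}}\nu(I)=\int_If(q(E))\,dE$. Averaging over $X$ gives the first identity. The second follows, since $\E\,\cN_H(I)=n\,\E\,\nu(I)$ by symmetry.
\end{proof}

Applying \eqref{eq:p} and Fact~\ref{fact:averaging} in dimension $n-1$ gives the crude bound
\begin{equation}\label{eq:crude}
\P(\|B^{-1}\|\ge t)\le2n/(\delta t).
\end{equation}

\subsection{The characteristic function of the Schur complement}
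Put $\chi(\theta):=\big\|\E[e^{i\theta S(E)}\mid\widehat H]\big\|_{L^2}$.

\begin{lemma}\label{lem:fourier}
There is $c_*>0$ so that, uniformly over $\delta\in[e^{-c_*n},1]$, $|E|\le2-\kappa$ and $L\ge1$,
\[ \int_{|\theta|\ge L}\chi(\theta)\,d\theta\le\frac CL+o(1). \]
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:quasi} to $B$, which has dimension $n-1$. Let $c_3\le1/8$ be at most half of the constant $c$ in that theorem, and fix $J\subseteq\{2,\dots,n\}$ of size $d=\lfloor\gamma(n-1)\rfloor$. Let $X'$ be an independent copy of $X$, and let $w$ agree with $X-X'$ on $J$ and vanish elsewhere. Put $x=2\theta n^{-1/2}B^{-1}w$.

We decouple as in \cite{KS} and \cite[Section 5]{CJMS}. Apply Cauchy--Schwarz in $X_{J^c}$ and expand the square. The resulting phase is affine in $X_{J^c}$, with gradient $x_{J^c}$. Hence
\[ \big|\E_X\,e^{i\theta n^{-1/2}\langle B^{-1}X,X\rangle}\big|^2\le\E_w\prod_{j\notin J}|\varphi(x_j)|\le\E_w\,e^{-\Psi(x_{J^c})}. \]
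Since $w$ is independent of $B$ and $Bx\in\R w$, Theorem~\ref{thm:quasi} gives
\begin{equation}\label{eq:chi}
\chi(\theta)^2\le\E\,e^{-c_3\|x\|^2}+2e^{-c_3n}+\P(\|x\|>e^{c_3n}).
\end{equation}
Suppose that $1\le|\theta|\le e^{c_3n/4}$ and $c_*\le c_3/10$. If $\|x\|>e^{c_3n}$, then $\|B^{-1}\|$ or $\|w\|$ exceeds $e^{c_3n/4}$. By \eqref{eq:crude} and Markov's inequality, this has probability at most $e^{-c_3n/8}$.

For the first term in \eqref{eq:chi}, put $\eta=|\theta|/n$ and
\[ W=\eta^2\big((\widehat H-E)^2+\eta^2\big)^{-1}=\eta\Im G^{(\{1\})}(E+i\eta). \]
Then $0\le W\le I$ and $\|x\|^2=4\eta^2\|(\widehat H-E)^{-1}w\|^2\ge4\langle Ww,w\rangle$. By Lemma~\ref{lem:smallball},
\[ \E_w\,e^{-c_3\|x\|^2}\le\exp(-c\Tr W_{J\times J}). \]
If $|\theta|\le n$, then \eqref{eq:rank} gives $\Tr W_{J\times J}\ge|\theta|\big(b_0d/n-\Lambda(E+i\eta)\big)-2$. By Theorem~\ref{thm:local}, this is at least $c|\theta|-2$ outside an event of probability $C\exp(-|\theta|^{1/9})$. If $|\theta|>n$, we use Lemma~\ref{lem:weights}(2). On $\cE$ we have $W\ge c\,\Pi$ for an orthogonal projection $\Pi$ of corank at most $d/2$, and so $\Tr W_{J\times J}\ge cd/2$. Altogether,
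\[ \chi(\theta)\le C\exp(-|\theta|^{1/9}/2)+e^{-c_4n}\qquad\text{for }1\le|\theta|\le e^{c_3n/4}, \]
where $c_4>0$ does not depend on $c_*$.

Take $c_*=\min\{c_3/10,c_4/3\}$ and integrate this bound over $L\le|\theta|\le e^{2c_*n}$. For larger $|\theta|$, the gaussian summand in $S(E)$ gives $\chi(\theta)\le e^{-\delta^2\theta^2/(2n)}$, and the integral of this over $|\theta|>e^{2c_*n}$ is $o(1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:density}}
Take $c_*$ from Lemma~\ref{lem:fourier}, applied with $\kappa/2$. By \eqref{eq:p} and Minkowski's inequality,
\begin{equation}\label{eq:wegner}
\rho_n(E)\le\|p(E)\|_{L^2}\le C\qquad\text{for }|E|\le2-\kappa/2.
\end{equation}

We begin with the second assertion. Since $\delta\ge e^{-c_*(n-1)}$, the bound \eqref{eq:wegner} also holds in dimension $n-1$. So $\P(\cN_{\widehat H}(I)\ge1)\le Cn|I|$. By interlacing, $\cN_H(I)\ge2$ implies $\cN_{\widehat H}(I)\ge1$. Hence symmetry, Fact~\ref{fact:averaging} and Cauchy--Schwarz give
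\begin{align*}
\E\big[\cN_H(I)\one\{\cN_H(I)\ge2\}\big]&=n\,\E\big[\nu(I)\one\{\cN_H(I)\ge2\}\big]\\
&\le n\int_I\E\big[p(E)\one\{\cN_{\widehat H}(I)\ge1\}\big]\,dE\le C(n|I|)^{3/2}.
\end{align*}

For the first assertion, it suffices to show that $\rho_n(E)-\rsc(E)\to0$ for every sequence $E=E_n$ in $[-2+\kappa,2-\kappa]$. We first claim that
\begin{equation}\label{eq:equi}
\rho_n(E)-\rho_n(E')\to0\qquad\text{for every sequence $E'$ with }n|E-E'|\to0.
\end{equation}
Fix $L\ge1$ and let $h_L$ be the centred gaussian density of variance $L^{-4}$. By Fourier inversion and Lemma~\ref{lem:fourier},
\[ |\rho_n(E)-\E\,h_L(S(E))|\le\int\big(1-e^{-\theta^2/(2L^4)}\big)\chi(\theta)\,d\theta\le\frac CL+o(1), \]
and the same holds at $E'$. The function $y\mapsto h_L(1/y)$ extends to a bounded Lipschitz function on $\R$. So \eqref{eq:equi} will follow if $G_{11}(E)-G_{11}(E')\to0$ in probability.

Fix $r\in(0,1)$. By \eqref{eq:wegner}, with probability at least $1-Cr$ the matrix $H$ has no eigenvalue within $r/n$ of $E$. On this event, for large $n$,
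\[ |G_{11}(E)-G_{11}(E')|\le2|E-E'|\int\frac{d\nu(\lambda)}{(\lambda-E)^2}\le\frac{4n|E-E'|}{r^2}\Im G_{11}(E+i/n). \]
The right-hand side tends to $0$ in $L^1$ by Corollary~\ref{cor:moments}. As $r$ is arbitrary, this proves \eqref{eq:equi}.

By Lemma~\ref{lem:MW} and a diagonal argument, there is a sequence $t_n\to0$ such that
\[ \frac1\pi\int_\R\frac{t_n/n}{(E'-E)^2+(t_n/n)^2}\,\rho_n(E')\,dE'=\frac1\pi\E\Im s_n(it_n)=\rsc(E)+o(1). \]
The range $|E'-E|>\kappa/2$ contributes $o(1)$, since $\int\rho_n=1$. The range $\sqrt{t_n}/n<|E'-E|\le\kappa/2$ contributes $O(\sqrt{t_n})$ by \eqref{eq:wegner}. The remaining range contributes $\rho_n(E)+o(1)$ by \eqref{eq:equi}. Thus $\rho_n(E)=\rsc(E)+o(1)$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

We first remove the gaussian noise.

\begin{proof}[Proof of Theorem~\ref{thm:dos}]
Apply Lemma~\ref{lem:density} with $\kappa/2$. Let $I^+$ and $I^-$ be obtained from $I$ by moving both endpoints outwards and inwards, respectively, by $\delta n$. The interval $I^-$ may be empty. With probability at least $1-e^{-n}$ we have $\max_j|g_j|\le n$, and then Weyl's inequality gives
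\[ \cN_H(I^-)\le\cN_{A/\sqrt n}(I)\le\cN_H(I^+). \]
Since $\delta$ is exponentially small, \eqref{eq:dos1} follows from Lemma~\ref{lem:density}. So does \eqref{eq:dos2}, because every nonnegative integer random variable $\cN$ satisfies
\[ \E\,\cN-\E[\cN\one\{\cN\ge2\}]\le\P(\cN\ge1)\le\E\,\cN.\qedhere \]
\end{proof}

Put $F_n(\eps)=\P(\smin(A)\le\eps n^{-1/2})$. This is the probability that $A/\sqrt n$ has an eigenvalue in $[-\eps/n,\eps/n]$. As $\rsc(0)=1/\pi$, Theorem~\ref{thm:dos} gives, uniformly for $0\le\eps\le2$,
\begin{equation}\label{eq:Fn}
F_n(\eps)\le\big(\tfrac2\pi+o(1)\big)\eps+O(e^{-cn}),\qquad F_n(\eps)=\big(\tfrac2\pi+o(1)\big)\eps+O(\eps^{3/2}+e^{-cn}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:ST}]
Both inequalities are trivial for $\eps>2$. For $\eps\le2$ and large $n$ they follow from the first part of \eqref{eq:Fn}, after decreasing $c$. The second part of \eqref{eq:Fn} shows that $2/\pi$ is optimal.

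It remains to treat finitely many values of $n$. The determinant of $A$ is affine in $A_{11}$, with slope equal to the determinant of the complementary minor. As $\zeta$ is non-constant, induction shows that $F_n(0)<1$ for every $n$. By right-continuity, $\sup_{\eps\ge0}(F_n(\eps)-2\eps/\pi)<1$. So the remaining values of $n$ are covered by decreasing $c$ once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The process $\Sine_1$ has intensity $1/\pi$ and is almost surely non-empty. So it almost surely avoids any given point, and $F$ is a continuous distribution function. By Theorem~\ref{thm:univ} with $E=0$, we have $F_n\to F$ pointwise, and hence uniformly. Letting $n\to\infty$ in \eqref{eq:Fn} gives $F(\eps)=2\eps/\pi+O(\eps^{3/2})$.

Fix a small $\eps_0>0$. For $\eps\le\eps_0$, \eqref{eq:Fn} now gives
\[ |F_n(\eps)-F(\eps)|\le\big(C\sqrt{\eps_0}+o(1)\big)F(\eps)+Ce^{-cn}, \]
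with $C,c$ independent of $\eps_0$. For $\eps\ge\eps_0$ we have $F(\eps)\ge F(\eps_0)>0$, so uniform convergence gives $|F_n(\eps)-F(\eps)|\le o(1)F(\eps)$. Let $\eps_0$ tend to $0$ sufficiently slowly with $n$. After decreasing $c$, this proves the theorem.
\end{proof}

\end{document}
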